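# Scalar curvature rigidity of arbitrary convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chai and Wang proved a scalar and mean curvature rigidity theorem for certain rotationally symmetric convex bodies in $\mathbb R^3$. We prove it for every convex body in $\mathbb R^n$, $n\ge3$. We assume no symmetry, no strict convexity, no boundary regularity and no spin condition.

## 1. Results

Let $K\subset\mathbb R^n$, $n\geq3$, be a compact convex set with nonempty interior. A boundary point is *regular*, an *edge point* or a *vertex* according as its normal cone has dimension $1$, $2$ or at least $3$.

A *fill-in* of $K$ is a compact connected domain $(M,g)$ in a smooth Riemannian $n$-manifold, together with a diffeomorphism between neighbourhoods of $\partial M$ and $\partial K$ that matches $M$ with $K$. This is the setting of [CW]. Let $\sigma,H$ and $\bar\sigma,\bar H$ be the boundary metric and mean curvature for $g$ and for the Euclidean metric.

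Locally $\partial K$ is the graph of a convex function $u$, and both mean curvatures have the form $a^{ij}(x,Du)D_{ij}u+b(x,Du)$. Since $D^2u$ is a measure, they are measures on the set of regular points. Where $\partial K$ is $C^2$, the inequality $H\ge\bar H$ between measures is the usual pointwise one.

**Theorem A.** *Let $(M,g)$ be a fill-in of an arbitrary convex body $K$. Suppose that*

1. *$R_g\ge0$ on $M$;*
2. *$H\ge\bar H$ as measures on the regular set;*
3. *$\sigma\ge\bar\sigma$ at $\bar H$-almost every regular point;*
4. *at $\mathcal H^{n-2}$-almost every edge point, the interior dihedral angle for $g$ is at most the Euclidean one.*

*Then $g$ is flat. Moreover, $M$ is isometric to a convex body $K'\subset\mathbb R^n$, and corresponding regular points of $\partial K$ and $\partial K'$ have the same outer normal.*

Nothing is assumed at vertices. The edge points may be dense, and the curvature may have a Cantor part. As cylinders show, $K'$ need not be congruent to $K$.

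Condition 2 cannot be weakened to an inequality almost everywhere for area. There are $C^1$ convex bodies whose second fundamental form vanishes almost everywhere [Z]. Take for $g$ a large multiple of the hemisphere metric in central projection. Hyperplanes are totally geodesic for $g$, so $H=\bar H=0$ almost everywhere and $\sigma\ge\bar\sigma$, but $R_g>0$.

### Previous results

- Chai–Wang [CW], following Gromov, treat rotationally symmetric bodies in $\mathbb R^3$ with flat, conical or nondegenerate smooth poles.
- Ko–Yao [KY1] treat convex bodies in $\mathbb R^3$ that are smooth, or have two parallel flat faces and a smooth side, or have one conical point satisfying an angle condition. In [KY2] they treat smooth convex domains in dimension four.
- Under a spin assumption there are results for smooth boundaries [Lo, BBCH], polyhedral boundaries [WXY, Br, BW, Y] and iterated conical singularities [JW]. Bi [Bi] proves dihedral rigidity for metrics on any convex polytope.
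- Without spin, after [WWZ] for $n\le4$, Wang–Wang–Xie–Zhu [WWXZ] prove rigidity of smooth strictly convex domains in all dimensions.

All these results require the boundary to be smooth or stratified by smooth pieces. Theorem A removes that requirement, and to my knowledge it is new even for $M=K\subset\mathbb R^3$. It also extends nonspin rigidity in all dimensions to weakly convex domains, cones and polytopes. In particular, it answers the questions in [CW, §6.3] about several boundary pieces and higher dimensions. It follows from the more general Theorem B in §2.

### The smooth input

We use the following theorem. Here $|\cdot|_{\rm tr}$ is the sum of the singular values.

**Theorem 0** ([WWXZ, Theorem 2.1], compact case). *Let $(M^n,g)$ be compact and oriented, with smooth boundary and $R_g>0$. If $N:\partial M\to\mathbb S^{n-1}$ is smooth and $H>|dN|_{\rm tr}$, then $\deg N=0$.*

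When $M=K$, only the case of a ball and a degree-one map is needed. That case also follows from the Dirac argument in [Br, §2] and [BBCH, §2].

Smoothing combined with a Fefferman–Phong estimate comes from [Br]. Contraction to a radial map by a logarithmic cutoff is used for polytopes in [Bi]. Metric variations and Reilly's formula are used for smooth rigidity in [WWXZ], and the Neumann form of Reilly's argument is that of [KM]. The main new steps are Lemmas 3.4 and 4.3 and the measure inequality (5.2).

## 2. Semiconvex domains

Put $m=n-1$. Let $M$ be a compact connected oriented domain in a smooth Riemannian $n$-manifold. Call $M$ *semiconvex* if a neighbourhood of $\partial M$ is identified with an open subset of $S\times\mathbb R$, where $S$ is a closed $m$-manifold, so that $\partial M$ is the graph of a semiconvex function $u:S\to\mathbb R$ and $M$ is the side $t\ge u(y)$. A function is semiconvex if it is locally convex plus smooth in charts.

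Identify $y\in S$ with $x=(y,u(y))$. Fix a background metric on $S$ and finitely many charts in which its volume is $dy$. The subdifferential $\partial u$ is upper semicontinuous, and
$$\mathcal N=\{(x,p):p\in\partial u(y)\}$$
is compact. Regular points, edge points and vertices are those where $\dim\partial u(y)$ is $0$, $1$ and at least $2$. At an edge point write $\partial u(y)=[p_-,p_+]$. Away from vertices, $\operatorname{av}$ denotes the mean over $p\in\partial u(y)$.

Put $\mu=|D^2u|+dy$. We use the following standard facts [AA, AFP].

**(F1)** $Du\in BV$. By Alberti's rank-one theorem, the singular part of $D^2u$ is $\xi\otimes\xi\,\lambda$, with $|\xi|=1$ and $\lambda\ge0$. The vertices are null for $\mathcal H^{m-1}$ and for $\mu$. Edge points are jump points of $Du$ with traces $p_\pm$. On them $\xi\parallel p_+-p_-$ and $\lambda=|p_+-p_-|\mathcal H^{m-1}$.

**(F2)** For $\Psi\in C^1$, the singular part of $D[\Psi(x,Du)]$ is $(\operatorname{av}\Psi_p\xi)\otimes\xi\,\lambda$. The absolutely continuous part obeys the usual chain rule.

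**(F3)** $\mu(B_r)\le Cr^{m-1}$ and $\operatorname{diam}\partial u(B_r)\le Cr^{1-m}\mu(B_{2r})$.

The first bound in (F3) follows by testing $\Delta u\ge-C$ against a cutoff. The second follows from the Poincaré inequality and the interior gradient estimate for convex functions.

Let $\nu(x,p)$ be the unit vector dual to $p-dt$. From now on "a.e." refers to $dy$, and the second fundamental form $A$ and its trace $H$ are computed from the absolutely continuous part of $D^2u$. Thus $A\ge-C$. With $J=\sqrt{\det g}$ we have $dA=J|p-dt|_g\,dy$.

A Hessian $\xi\otimes\xi$ contributes $|\xi|_\sigma|\nu_p\xi|\,\tau\otimes\tau$ to the second fundamental form. Here $\tau$ is the unit vector along $\nu_p\xi$, and $|\nu_p\xi|=|\xi|_\sigma/|p-dt|_g$. The factor
$$\mathsf j=\sqrt{\det\sigma}\,|\xi|_\sigma=J\,|(p-dt)\wedge\xi|_g$$
is constant along $\partial u(y)$. Define a measure $\kappa$ on $\mathcal N$ by
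$$\int\Psi\,d\kappa=\int\mathsf j\,\operatorname{av}(\Psi\,|\nu_p\xi|)\,d\lambda .$$
Let $\mathbf H^s$ be its projection to $S$, and put $\mathbf H=H\,dA+\mathbf H^s$.

If $W(x,\nu)\perp\nu$ is smooth, its distributional divergence on $\partial M$ has total mass zero. By (F2), this says
$$\int\operatorname{div}W\,dA+\int\langle W_\nu\tau,\tau\rangle\,d\kappa=0. \tag{2.1}$$

Let $\mathsf N(x,p)\in\mathbb S^m$ be smooth near $\mathcal N$. Call it *admissible* if $\langle\mathsf N,Z\rangle>0$ on $\mathcal N$ for some smooth $Z:S\to\mathbb S^m$ of nonzero degree. Put
$$N=\mathsf N(x,Du),\qquad F=H-|dN|_{\rm tr},\qquad \alpha=\operatorname{av}|\nu_p\xi|,\qquad\beta=\operatorname{av}|\mathsf N_p\xi| .$$
The singular counterpart of $F\ge0$ is
$$\beta\le\alpha\quad\lambda\text{-almost everywhere}. \tag{S}$$

**Theorem B.** *Let $M$ be semiconvex and $n\ge3$. Let $\Theta_x:T_x^*M\to\mathbb R^n$ be a smooth family of linear maps near $\partial M$, with $\Theta(p-dt)\ne0$ on $\mathcal N$. Suppose that $\mathsf N=\Theta(p-dt)/|\Theta(p-dt)|$ is admissible. If $R_g\ge0$, $F\ge0$ a.e., and (S) holds, then there is an isometry of $M$ onto a convex body in $\mathbb R^n$ under which $N$ is the Gauss map.*

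Every smooth map $N$ of nonzero degree on a smooth boundary has this form. So Theorem B includes the full equality case of Theorem 0.

For such an $\mathsf N$, each segment $[p_-,p_+]$ is mapped either to a point or diffeomorphically onto a minimizing arc $[N_-,N_+]$. At an edge point, (S) therefore says $\angle(N_-,N_+)\le\angle(\nu_-,\nu_+)$.

**Proof of Theorem A from Theorem B.** Assume $0\in\operatorname{int}K$ and write points as $e^{-t}y$ with $y\in S=\mathbb S^m$. Then $u$ is the logarithm of the gauge of $K$, which is semiconvex. Let $\Theta$ be the Euclidean identification of covectors with vectors. Then $N$ is the Euclidean normal, and $Z(y)=y$ shows admissibility.

At a.e. point where $\bar H>0$, conditions 2 and 3 give $|dN|_{\rm tr}\le\bar H\le H$. Where $\bar H=0$ we have $dN=0$ and $H\geq0$. So $F\ge0$ a.e.

On the regular set, the singular part of condition 2 reads $|\xi|_\sigma\alpha\ge|\xi|_{\bar\sigma}\beta$. Condition 3 gives $|\xi|_\sigma\le|\xi|_{\bar\sigma}$, so (S) holds there. At edge points (S) is condition 4. Theorem B now applies if $M$ is orientable.

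Otherwise the orientation cover has two boundary spheres. Composing $\Theta$ with a reflection on one of them gives degree $\pm2$. Theorem B would make this cover a convex body, whose boundary is connected. So this case does not occur. ∎

## 3. A spectral inequality

In this section $\mathsf N$ is any admissible map, and $R_g$ may have either sign. Put $c_n=4(n-1)/(n-2)$.

**Proposition 3.1.** *Suppose (S) holds and $F\ge q$ a.e., where $q\in L^\infty(S)$. Then the lowest eigenvalue of*
$$Q(\phi)=\int_M(c_n|\nabla\phi|^2+R_g\phi^2)+2\int_{\partial M}q\phi^2$$
*is at most zero.*

### 3.1 Mollification

Take a smooth nonnegative cutoff equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Apply it to $\operatorname{dist}(y,z)/r$ and normalize to get a probability kernel $k_r(y,z)$. Let $T_r$ be the resulting operator on functions and measures.

In a chart, $k_r(y,y+rv)=r^{-m}k(r,y,v)$, with $k$ smooth up to $r=0$ and $\int\partial_yk\,dv=0$. Write $o_r$ for any uniformly bounded family of functions tending to zero a.e. as $r\to0$. Differentiating under the integral gives $DT_r\zeta=T_rD\zeta+o_r$ for bounded $\zeta\in BV$.

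Put $u_r=T_ru+Cr\ge u$. In the same way,
$$Du_r=T_rDu+O(r),\qquad D^2u_r=T_rD^2u+o_r .$$
The graph $x_r=(y,u_r(y))$ bounds a smooth domain $M_r\subset M$. The points $(x_r,Du_r)$ approach $\mathcal N$ uniformly. Also $Du_r\to Du$ and $A_r\to A$ a.e. With $\omega_r(y)=r^{-m}\mu(B_r(y))\geq c$, we have
$$A_r\ge-C,\qquad |A_r|\le C\omega_r\le C/r,\qquad H_r+C_0\ge c\,\omega_{r/2}. \tag{3.1}$$

The domains $M_r$ have collars uniformly bi-Lipschitz to $S\times[0,1]$. Write $\|\phi\|$ for the $H^1(M_r)$ norm. The trace embedding gives
$$\int_S|\chi|\phi^2\le C\|\chi\|_{L^m}\|\phi\|^2. \tag{3.2}$$

For a graph with 2-jet $(x,p,B)$ we have $F\,dA=(f(x,p,B)+O(1))\,dy$, where
$$f(x,p,B)=\sqrt{\det\sigma}\left(\frac{\operatorname{tr}_\sigma B}{|p-dt|_g}-|\mathsf N_pB|_{\rm tr}\right).$$
This function is concave, positively homogeneous and Lipschitz in $B$. It is Lipschitz in $(x,p)$ with constant $C|B|$, and $f(x,p,\xi\otimes\xi)=\mathsf j(|\nu_p\xi|-|\mathsf N_p\xi|)$. The hypotheses of Proposition 3.1 therefore give the inequality of measures
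$$\operatorname{av}f(x,p,D^2u)\ge-C\,dy. \tag{3.3}$$

### 3.2 Coordinates on a hemisphere

For $w\perp Z$ with $|w|<1$, put $[w]=w+\sqrt{1-|w|^2}\,Z$. Fix $b<1$ such that, near $\mathcal N$, the map $\mathsf N$ takes values in the convex cap $|w|\le b$. The spherical norm in these coordinates is
$$|\dot w|_w^2=|\dot w|^2+\frac{\langle w,\dot w\rangle^2}{1-|w|^2}.$$
So $|\dot w|_w\le1$ exactly when the matrix with columns $w,\dot w$ has operator norm at most $1$. Consequently,
$$\{(w,\dot w):|w|\le b,\ |\dot w|_w\le a\}\ \text{ is convex for each }a\ge0. \tag{3.4}$$

For a section $w$ of $Z^\perp$ with $|w|\le b$, let $\nabla w$ be the projected derivative. Then $|d[w](X)|=|\nabla_Xw|_w+O(|X|)$.

For $0\le\vartheta\le1$, the map $[w]\mapsto[\vartheta w]$ is $\vartheta$-Lipschitz on each cap. It depends smoothly on $(y,\vartheta)$ and is the identity at $\vartheta=1$. Thus, for a function $\vartheta:S\to[0,1]$,
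$$|d[\vartheta w]|_{\rm tr}\le\vartheta|d[w]|_{\rm tr}+C(1-\vartheta)+C|d\vartheta|. \tag{3.5}$$

Define $w^0$ by $[w^0]=\mathsf N(x_r,Du_r)$.

### 3.3 Three lemmas

Let $V_\eta$ be the compact set of points where $\partial u(y)$ contains a closed two-dimensional disc of radius $\eta$.

**Lemma 3.2.** *Given $\eta,\epsilon>0$, there is a smooth $\psi:S\to[0,1]$ that vanishes near $V_\eta$, equals $1$ outside a closed set of volume at most $\epsilon$, and satisfies $\int_S|d\psi|\phi^2\le\epsilon\|\phi\|^2$.*

*Proof.* Work in a chart and add a quadratic to make $u$ convex. Let $y_i$ be $\rho$-separated points of $V_\eta\cap B_{\rho'}$, where $\rho\le\rho'$. By monotonicity of $\partial u$, the sets $y_i+\rho'\partial u(y_i)$ are also $\rho$-separated. Their $\rho/2$-neighbourhoods are disjoint, have volume at least $c(\eta\rho')^2\rho^{m-2}$, and lie in a ball of radius $C\rho'$. So there are at most $C_\eta(\rho'/\rho)^{m-2}$ points $y_i$.

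Put $d=\operatorname{dist}(\cdot,V_\eta)$. It follows that $\operatorname{vol}(B_{\rho'}\cap\{d<\rho\})\le C_\eta\rho^2(\rho')^{m-2}$, and hence
$$\int_{B_{\rho'}}d^{-3/2}\le C_\eta(\rho')^{m-3/2}.$$
The Fefferman–Phong trace inequality [Br, Appendix] says that if $\chi\ge0$ and $\int_{B_\rho}\chi^{3/2}\le\rho^{m-3/2}$ on all balls, then $\int_S\chi\phi^2\le C\|\phi\|^2$. Thus $\int_S\phi^2/d\le C_\eta\|\phi\|^2$.

Take a smoothed logarithmic cutoff between $d=a^2$ and $d=a$. It satisfies $|d\psi|\le C/(d\,|\log a|)$, so a small $a$ works. ∎

**Lemma 3.3.** *For $L\ge1$ and small $r$,*
$$\int_S\omega_{Lr}\phi^2\le C_L\Big(\int_S\omega_{r/2}\phi^2+\|\phi\|^2\Big).$$

*Proof.* The scaled trace and Poincaré inequalities give
$$\int_{B_{Lr}(z)}\phi^2\le C_L\Big(\int_{B_{r/2}(z)}\phi^2+r\int_{B_{Lr}(z)\times[0,Lr]}|\nabla\phi|^2\Big).$$
Integrate against $r^{-m}d\mu(z)$, and use Fubini and (F3). ∎

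**Lemma 3.4.** *Given $L\ge1$ and $\gamma>0$, there is $\eta>0$ with the following property. Let $S'\subset S\setminus V_\eta$ be compact. For all small $r$ and all $y_0\in S'$, there is a smooth section $w$ of $Z^\perp$ over $B_{2Lr}(y_0)$ with $|w|\le b$ and*
$$|\nabla_Xw|_w\le|A_rX|+\frac\gamma r|X|,\qquad |w-w^0|\le Cr\omega_r+\gamma. \tag{3.6}$$
*The constant $C$ does not depend on $L$ or $\gamma$.*

*Proof.* If $y\notin V_\eta$, the convex set $\partial u(y)$ lies within $C\eta$ of a line, namely the line through a diameter.

Suppose the lemma fails. By upper semicontinuity there are counterexamples $(y_j,r_j)$ with $y_j\to y_*$ and $jr_j\to0$, such that in a fixed chart $\partial u(B_{jr_j}(y_j))$ lies within $o(1)$ of a line. A subsequence of
$$v_j(z)=\frac{u(y_j+r_jz)-u(y_j)}{r_j}$$
converges locally uniformly to a convex function $v$ whose gradient lies in a line. After a rotation, $Dv=(a(z_1),p')$, with $p'$ constant and $a$ nondecreasing. Let $I$ be the closed convex hull of the range of $a$. Then $I\times\{p'\}\subset\partial u(y_*)$.

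On compact sets, $\partial v_j$ approaches $I\times\{p'\}$ uniformly, and $Dv_j\to Dv$ in $L^1$. The measures $D^2v_j\ge-Cr_j$ converge weakly to $a'\,e_1\otimes e_1$. Hence all their entries other than $D_{11}v_j$ tend to zero in local mass, and so does the negative part of $D_{11}v_j$.

For $a$ near $I$, let $\theta(a)$ and $\bar\theta(a)$ be the arclength functions of the curves $\nu(x_*,(a,p'))$ and $\mathsf N(x_*,(a,p'))$. Put $G=\theta-\bar\theta\in C^1$. Then $f(x_*,(a,p'),e_1\otimes e_1)$ is a fixed positive multiple of $G'(a)$. Rescaling (3.3) and using the Lipschitz bounds on $f$, we see that the negative part of
$$D_1[G(\partial_1v_j)]=\operatorname{av}G'(p_1)\,D_{11}v_j$$
tends to zero in local mass. Therefore $G\circ a$ is nondecreasing outside a null set.

Outside that null set, the distance between two values of $\mathsf N(x_*,Dv)$ is thus at most the difference of the corresponding values of $\theta\circ a$. Geodesic interpolation in the cap gives a $1$-Lipschitz curve $[\Phi]$, defined on $\mathbb R$, with
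$$[\Phi(\theta(a(z_1)))]=\mathsf N(x_*,Dv(z))\quad\text{a.e.} \tag{3.7}$$
By (3.4), mollification gives a smooth $\tilde\Phi$ within $\gamma/2$ of $\Phi$ such that $[\tilde\Phi]$ is still $1$-Lipschitz.

The maps $z\mapsto Du_{r_j}(y_j+r_jz)$ converge smoothly on compact sets to a mollification $(\tilde a(z_1),p')$ of $Dv$. Let $w(y_j+r_jz)$ be the projection of $\tilde\Phi(\theta(\tilde a(z_1)))$ to $Z^\perp$. Locally uniformly in $z$ and $X$,
$$\lim r_j|\nabla_Xw|_w\le|\partial_X(\theta\circ\tilde a)|=\lim r_j|A_{r_j}X|.$$
This gives the first inequality in (3.6) for large $j$.

For the second, both sides of (3.7) are $C$-Lipschitz functions of $a\in I$. Their difference at $\tilde a(z_1)$ is therefore at most $C$ times the mean of $|Dv-(\tilde a(z_1),p')|$ over the unit ball about $z$. This mean is the locally uniform limit of the mean of $|Du-Du_{r_j}(y)|$ over $B_{r_j}(y)$, where $y=y_j+r_jz$. By the Poincaré inequality, the latter is at most $Cr_j\omega_{r_j}(y)$. So (3.6) holds for large $j$, a contradiction. ∎

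### 3.4 Proof of Proposition 3.1

Fix a small $\epsilon>0$. We choose, in this order: a small $\delta$ and $L=1/\delta$; a small $\gamma\le\delta$; $\eta$ from Lemma 3.4; $\psi$ from Lemma 3.2; and a small $r$. Unsubscripted constants are independent of these choices. Put
$$S'=\operatorname{supp}\psi,\qquad E=\{y\in S':r\omega_{2r}(y)>\delta\}.$$

*Step 1: small oscillation.* Let $y\in S'\setminus E$. By (F3), $\partial u(B_r(y))$ lies within $C\delta$ of $Du_r(y)$. Jensen's inequality and (3.3) give $f(x_r,Du_r,T_rD^2u)\ge-C-C\delta\omega_r$ at $y$. Thus
$$|d[w^0]|_{\rm tr}\le H_r+C+C\delta\omega_r\quad\text{on }S'\setminus E. \tag{3.8}$$

*Step 2: gluing.* Take a maximal $Lr$-separated set $\{y_i\}_{i\ge1}$ in $E$. Let $w^i$ be the sections given by Lemma 3.4, and let $\Omega=\bigcup B_{2Lr}(y_i)$. Choose a smooth partition of unity $\{\chi_i\}_{i\ge0}$ such that $\chi_0=0$ on $E$, $\operatorname{supp}\chi_i\subset B_{2Lr}(y_i)$ for $i\geq1$, and $\sum|d\chi_i|\le C\delta/r$. For $w=\sum\chi_iw^i$,
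$$\nabla w=\sum_{i\ge0}\chi_i\nabla w^i+\sum_{i\ge1}d\chi_i\,(w^i-w^0).$$
By (3.6), the second sum is bounded by $C\delta\omega_r+C\gamma r^{-1}1_\Omega$.

Where $\chi_0=0$, (3.4) shows that the first sum satisfies the first inequality of (3.6). Summing over an eigenbasis of $A_r$ bounds its trace norm by $H_r+C+m\gamma/r$.

A point of $S'$ where $\chi_0>0$ lies outside $E$. There all the $w^i$ involved are within $C\delta$ of $w$, so $|\cdot|_w\le(1+C\delta)|\cdot|_{w^i}$. We bound the first sum using (3.1), (3.6), (3.8) and the triangle inequality.

Finally, $r\omega_{2r}(y_i)>\delta$ implies
$$1/r\le C_\delta\,\omega_{4Lr}\quad\text{on }\overline\Omega. \tag{3.9}$$
In both cases we obtain
$$|d[w]|_{\rm tr}\le H_r+C+C\delta\omega_r+C_\delta\gamma\,\omega_{4Lr}\quad\text{on }S'.$$

*Step 3: contraction.* The map $N_r=[(1-\epsilon)\psi w]$ is smooth and homotopic to $Z$. Put $F_r=H_r-|dN_r|_{\rm tr}$. By (3.5), $F_r\ge\mathcal E_r-C$ on all of $S$, where
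$$\mathcal E_r=\epsilon(H_r+C_0)-C\delta\omega_r-C_\delta\gamma\,\omega_{4Lr}-C|d\psi|.$$
By (3.1) and Lemmas 3.2 and 3.3, choosing first $\delta$ and then $\gamma$ small gives
$$\int_{\partial M_r}\mathcal E_r\phi^2\ge-C\epsilon\|\phi\|^2.$$

At a.e. point, $\omega_\rho$ stays bounded as $\rho\to0$. By (3.9), such a point lies outside $\overline\Omega$ for small $r$. If also $\psi=1$ near it, (3.5) gives
$$\liminf_{r\to0}(F_r-\mathcal E_r)\ge(1-\epsilon)F-C\epsilon\ge q-C\epsilon .$$
The remaining points have volume at most $\epsilon$, and $F_r-\mathcal E_r\geq -C$ everywhere. By (3.2) and dominated convergence, for small $r$,
$$\int_{\partial M_r}(F_r-q)\phi^2\ge-C\epsilon^{1/m}\|\phi\|^2. \tag{3.10}$$

*Step 4: conformal change.* Suppose $Q$ has positive lowest eigenvalue. Then $Q\ge c_0\|\cdot\|^2_{H^1(M)}$ for some $c_0\in(0,c_n)$. For small $r$, the same form on $M_r$ is at least $\frac12c_0\|\cdot\|^2$. Indeed, otherwise extend normalized counterexamples boundedly to $M$ and take a weak limit. Compactness of the trace and lower semicontinuity make $Q-c_0\|\cdot\|^2$ negative on that limit.

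For small $\epsilon$, (3.10) shows that the form on $M_r$ stays positive when $q$ is replaced by $F_r$, and hence by some smooth $\tilde q<F_r$. Let $\phi>0$ be its first eigenfunction. The metric $\phi^{4/(n-2)}g$ has positive scalar curvature, and its boundary mean curvature is
$$\phi^{-2/(n-2)}(H_r-\tilde q)>\phi^{-2/(n-2)}|dN_r|_{\rm tr}.$$
The right side is the trace norm of $dN_r$ in the new metric. This contradicts Theorem 0. ∎

## 4. First variation

Assume from now on the hypotheses of Theorem B. Proposition 3.1 with $q=\min(F,1)$ forces $R_g=0$ and $F=0$ a.e.

For $g_s=g+sh$ and potentials $q_s=O(s)$ in $L^\infty$, the lowest eigenvalue is
$$\frac1{\operatorname{vol}M}\Big(\int_MR_{g_s}+2\int_{\partial M}q_s\Big)+O(s^2). \tag{4.1}$$
Taking $h$ supported in the interior and $q_s=0$ gives $\int\langle\operatorname{Ric},h\rangle\ge0$ for all such $h$. Hence $\operatorname{Ric}=0$.

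A *variation* is a pair $(h,Y)$, where $h$ is a smooth symmetric tensor and $Y(y,\cdot)$ is a smooth family of vector fields on $\mathbb S^m$. Let $g_s=g+sh$, and let $\mathsf N_s$ be the normalization of $\mathsf N+sY(y,\mathsf N)$. Write $\nabla Y$ for the derivative on the sphere. Put $P=(dN^*dN)^{1/2}$ and $P'=(dN\,dN^*)^{1/2}$, so that $\operatorname{tr}P=\operatorname{tr}P'=H$.

Apply the triangle inequality to the singular value decomposition of $dN$. This gives $F_s\ge s\dot F-O(s^2)(1+H)$, where
$$\dot F:=\dot H+\tfrac12\langle h,P\rangle-\langle\nabla Y,P'\rangle-|d_yY|_{\rm tr}.$$
The usual variation formulas are
$$\dot R=\operatorname{div}(\operatorname{div}h-d\operatorname{tr}h),\qquad 2\dot H=(d\operatorname{tr}h-\operatorname{div}h)(\nu)-\operatorname{div}(h\nu)^\top-\langle h,A\rangle. \tag{4.2}$$
In particular, $\dot H=\frac12h(\nu,\nu)H-\langle h,A\rangle+O(1)$. If $e$ is the unit direction of $\mathsf N_p\xi$, then
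$$\dot\alpha=\operatorname{av}\big[\tfrac12(h(\nu,\nu)-h(\tau,\tau))|\nu_p\xi|\big],\qquad\dot\beta=\operatorname{av}\big[\langle\nabla_eY,e\rangle|\mathsf N_p\xi|\big].$$

**Lemma 4.1.** *Let $\epsilon\ge0$. Suppose that, for some constant $C'$,*
$$\dot F\ge-C'-\epsilon H\ \text{ a.e.},\qquad\dot\alpha-\dot\beta\ge-C'(\alpha-\beta)-\epsilon\alpha\ \ \lambda\text{-a.e.}$$
*Then, with $C$ independent of $C'$ and of the variation,*
$$\int\Big(\tfrac12\langle h,P-A\rangle-\langle\nabla Y,P'\rangle-|d_yY|_{\rm tr}\Big)dA\le\int\frac{\dot\alpha}\alpha\,d\mathbf H^s+C\epsilon .$$

*Proof.* We may assume $\epsilon>0$. The field $Z-\langle Z,N\rangle N$ has spherical derivative $-\langle Z,N\rangle\mathrm{Id}$. Add $C_1\epsilon$ times this field to $Y$, where $C_1\langle Z,\mathsf N\rangle\ge2$ on $\mathcal N$. The left side of the conclusion changes by at most $C\epsilon$, and now
$$\dot F\ge\epsilon H-C'',\qquad\dot\alpha-\dot\beta\ge\epsilon\alpha-C''(\alpha-\beta).$$
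For small $s>0$, the pair $(g_s,\mathsf N_s)$ therefore satisfies (S), and $F_s/s$ is uniformly bounded below.

Apply Proposition 3.1 with $q_s=\min(F_s,js)$. Use (4.1) and Fatou's lemma as $s\to0$, and then let $j\to\infty$. This gives $\int\dot R+2\int\dot F\le0$. By (4.2), and (2.1) with $W=(h\nu)^\top$,
$$\int\dot R+2\int\dot H\,dA=-\int\langle h,A\rangle\,dA-\int(h(\nu,\nu)-h(\tau,\tau))\,d\kappa .$$
The last integral equals $2\int(\dot\alpha/\alpha)\,d\mathbf H^s$. ∎

**Lemma 4.2.** *$P=A$ a.e.*

*Proof.* Given a smooth $h$, let $O_h\subset S$ be the open set where $h(\nu,\nu)>3\|h|_{\nu^\perp}\|_{\rm op}$ for all $p\in\partial u(y)$. Take $0\le\chi\in C_c^\infty(O_h)$. Since $|A|_{\rm tr}\le H+C$, the variation $(\chi h,0)$ satisfies the hypotheses of Lemma 4.1 with $\epsilon=0$. So
$$\int\chi\langle h,P-A\rangle\,dA\le C_h\int\chi\,d\mathbf H^s .$$
As $\mathbf H^s$ is singular, $\langle h,P-A\rangle\le0$ a.e. on $O_h$.

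Let $h$ run through a countable $C^0$-dense family. At a regular point $y$, the tangential parts of those $h$ with $y\in O_h$ are dense among all symmetric forms. Hence $P=A$ a.e. ∎

Let $\hat N=N$ at regular points. At edge points, let $\hat N\in\mathbb R^n$ be the mean of the constant-speed arc from $N_-$ to $N_+$.

**Lemma 4.3.** *$\int\hat N\,d\mathbf H=0$.*

*Proof.* Fix $a\in\mathbb R^n$ and put $\varphi=-\langle a,\hat N\rangle$. It suffices to prove $\int\varphi\,d\mathbf H\ge0$. The field $Y_a=a-\langle a,N\rangle N$ has $\nabla Y_a=-\langle a,N\rangle\mathrm{Id}$. We correct it locally so that Lemma 4.1 applies. Fix $\epsilon>0$.

*A pointwise criterion.* Regard $\mathsf N$ as a function of $(x,\nu)$. For a symmetric $B\ge0$ on $\nu^\perp$, put
$$\mathcal G(B)=\tfrac12h(\nu,\nu)\operatorname{tr}B-\tfrac12\langle h,B\rangle-\big\langle\nabla Y,(\mathsf N_\nu B^2\mathsf N_\nu^*)^{1/2}\big\rangle .$$
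Suppose that, for a bounded function $\ell(y)$,
$$\mathcal G(B)>\ell\,(1-|\mathsf N_\nu B|_{\rm tr})-\epsilon\qquad\text{for all }p\in\partial u(y),\ B\ge0,\ \operatorname{tr}B=1. \tag{4.3}$$
Then the hypotheses of Lemma 4.1 hold. For the second one, take $B=\tau\otimes\tau$, multiply by $|\nu_p\xi|$ and average. For the first, recall that $A=P\ge0$ and $dN=\mathsf N_\nu A+O(1)$. The matrix absolute value is Lipschitz in finite dimensions, so $\dot F=\mathcal G(A)+O(1)$ and $H-|\mathsf N_\nu A|_{\rm tr}=O(1)$.

If (4.3) holds at one point with $\ell$ constant, it holds nearby, by upper semicontinuity. It is preserved when triples $(h,Y,\ell)$ are combined by a partition of unity on $S$.

*Local choices.* At a regular point $y_0$, take $Y=Y_a$, $\ell=\varphi(y_0)$, and any $h$ equal to $2\varphi(y_0)\nu\otimes\nu$ at $y_0$. Then (4.3) holds at $y_0$.

At an edge point $y_0$, let $\nu_0$ be the unit bisector of $\nu_\pm$. Let $\theta\in(0,\pi)$ be their angle and $\Pi$ their orthogonal complement. At $y_0$ take
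$$h=c_1\,\nu_0\otimes\nu_0-\Lambda g|_\Pi .$$
Then $\dot\alpha/\alpha=c_1\sin\theta/(2\theta)$, and we choose $c_1$ to make this $\varphi(y_0)$. We first arrange (4.3) for $B=\tau\otimes\tau$.

- If $\mathsf N$ is constant on the segment, take $Y=Y_a$ and $\ell$ sufficiently negative.
- Otherwise take $\ell=\varphi(y_0)$ and require $\mathcal G(\tau\otimes\tau)=\ell(1-|\mathsf N_\nu\tau|)$. This prescribes $\langle\nabla_eY,e\rangle=\partial_e\langle Y,e\rangle$ along the arc $[N_-,N_+]$. By the choice of $c_1$, its mean over that arc is $\varphi(y_0)$, the same as for $Y_a$. So there is a smooth solution $Y$, independent of $y$, with $Y=Y_a$ at $N_\pm$.

The $\Lambda$-term adds $\frac\Lambda2\operatorname{tr}_\Pi B$ to $\mathcal G(B)$. For $\operatorname{tr}B=1$, this is positive unless $B=\tau\otimes\tau$. By compactness, (4.3) holds at $y_0$ for large $\Lambda$.

The zero triple satisfies (4.3) everywhere.

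*Cost of the local choices.* Define
$$\operatorname{cost}(B_\rho)=\int_{B_\rho}\big(|\nabla(Y-Y_a)|\,H+\rho^{-1}|Y-Y_a|\big)dA+\int_{B_\rho}\Big|\frac{\dot\alpha}\alpha-\varphi\Big|\,d\mathbf H^s .$$
For the zero triple, the cost is at most $C\rho^{m-1}$, by (F3).

Let $\Sigma_0$ consist of the vertices and of those edge points at which $y\mapsto\partial u(y)$ is not $\mu$-approximately continuous in the Hausdorff metric. By (F1) and the differentiation theorem, $\mathcal H^{m-1}(\Sigma_0)=0$. For $y_0\notin\Sigma_0$, the triple chosen at $y_0$ satisfies
$$\operatorname{cost}(B_\rho(y_0))=o(\mu(B_\rho(y_0))).$$
At a regular point, the first integral vanishes and the second integrand tends uniformly to zero. At an edge point, $\mu(B_\rho)\ge c\rho^{m-1}$ by (F3), while $\int_{B_\rho}|Y-Y_a|\,dA=o(\rho^m)$ because $N$ has traces $N_\pm$. For the other two terms, approximate continuity shows that all but $o(\mu(B_\rho))$ of $\mu|_{B_\rho}$ is carried by edge points whose segments are close to $\partial u(y_0)$.

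*Patching.* Since $\mu\ge dy$, every point has arbitrarily small radii with $\mu(B_{10\rho})\le10^{m+1}\mu(B_\rho)$. So for each $y_0\notin\Sigma_0$ we can choose $\rho$ such that (4.3) holds on $B_{10\rho}$ and $\operatorname{cost}(B_{10\rho})\le\epsilon\mu(B_\rho)$. Cover $\Sigma_0$ by balls with $\sum\rho^{m-1}\le\epsilon$, and assign the zero triple to these.

Take a finite subcover of $S$. By Vitali's lemma, the balls of the first kind may be replaced by the threefold enlargements of a disjoint subfamily. We obtain a finite cover by balls $B^i$ of radii $\rho_i$, with triples satisfying (4.3) on $2B^i$, and with $\sum\operatorname{cost}(2B^i)\le C\epsilon$.

There is a smooth partition of unity with $\operatorname{supp}\chi_i\subset2B^i$ and $|d\chi_i|\le C/\rho_i$, as in [HP]. To construct it, order the balls by decreasing radius, take standard cutoffs $\psi_i$, and mollify $\max_{j\le i}\psi_j-\max_{j<i}\psi_j$.

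The triple $\sum\chi_i(h_i,Y_i,\ell_i)$ satisfies (4.3), and $d_yY=\sum d\chi_i\,(Y_i-Y_a)$. Lemmas 4.1 and 4.2 give
$$\int\varphi\,d\mathbf H\ge-C\epsilon-C\sum\operatorname{cost}(2B^i)\ge-C\epsilon .$$
Let $\epsilon\to0$. ∎

## 5. Proof of Theorem B

### 5.1 Reilly's formula in graph coordinates

Let $W$ be a vector field along a smooth boundary. Put $z=\langle W,\nu\rangle$ and
$$\mathcal R=2\,dz(W^\top)-A(W^\top,W^\top)-Hz^2 .$$
On a Ricci-flat domain, Reilly's formula for $W=\nabla U$ reads
$$\int|\nabla^2U|^2-(\Delta U)^2=\int\mathcal R\,dA.$$

Put $\varrho=|p-dt|_g^{-1}=-\langle\partial_t,\nu\rangle$. Write $W=V-\zeta\partial_t$ with $V$ tangent to the graph, so that $z=\varrho\zeta$. Up to smooth functions of $(x,Du)$, we have $d\varrho=-A(\partial_t^\top,\cdot)$ and $\operatorname{div}\partial_t^\top=\varrho H$. Expanding and using $\varrho\,dA=J\,dy$ gives
$$\big[\mathcal R+\operatorname{div}(\varrho\zeta^2\partial_t^\top)\big]dA=\big[J\big(2\,d\zeta(V)-D^2u(V,V)\big)+\mathcal L\big]dy. \tag{5.1}$$
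Here $V$ is identified with its projection to $S$, and $\mathcal L$ is a quadratic form in $(V,\zeta)$ with coefficients smooth in $(x,Du)$.

This is an algebraic identity that involves no derivatives of $V$. On its right side, the coefficients of $d\zeta$ and $D^2u$ do not depend on $Du$. That is what allows mollification.

### 5.2 A measure inequality

Let $\mathbf c$ be the mean of $N$ with respect to $dA$. Put $z=N-\mathbf c$ and $\zeta=z/\varrho\in BV(S,\mathbb R^n)$. We use (5.1) summed over the $n$ components, with $V=(V_1,\dots,V_n)$.

Let $\mathfrak d$ be the distributional divergence of $\varrho|\zeta|^2\partial_t^\top$ on $\partial M$, and put
$$\mathfrak m=\mathfrak d+(2\langle\hat N,\mathbf c\rangle-|\mathbf c|^2)\mathbf H .$$
By Lemma 4.3, $\mathfrak m(S)=-|\mathbf c|^2\mathbf H(S)$. We claim that in each chart, for every constant $V$,
$$J\big(2\,D\zeta(V)-D^2u(V,V)\big)+\mathcal L\,dy\le\mathfrak m. \tag{5.2}$$
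Note that $1-|z|^2=2\langle N,\mathbf c\rangle-|\mathbf c|^2$.

*Absolutely continuous part.* By Lemma 4.2, $A$ has an orthonormal eigenbasis $e_i$ with eigenvalues $a_i\geq0$, and $|dz(e_i)|=a_i$. Put $X_i=\langle W,e_i\rangle\in\mathbb R^n$. Then
$$\mathcal R\le\sum a_i(2|X_i|-|X_i|^2)-H|z|^2\le H(1-|z|^2). \tag{5.3}$$
Together with (5.1), this proves this part of (5.2).

*Singular part on the regular set.* The terms of (5.1) that are linear in $(D^2u,d\zeta)$ form an identity by themselves. Evaluate it on the singular densities given by (F2). Then $A$ becomes a positive multiple of $\tau\otimes\tau$, and $dz$ becomes the same multiple of $\mathsf N_\nu\tau\otimes\tau$. By (S), $|\mathsf N_\nu\tau|\le1$. So (5.3) applies again.

*Jump part.* Let $p$ run from $p_-$ to $p_+$, with $\xi$ pointing along $\dot p$. Let $N$ run along $[N_-,N_+]$ at $\beta/\alpha\le1$ times the speed of $\nu(x,p)$. Put $\zeta=(N-\mathbf c)/\varrho$ along this path. Evaluate the same linear identity on $(\dot p\otimes\xi,\dot\zeta\otimes\xi)$, apply (5.3), and integrate along the path.

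The right side of (5.1) and the divergence term are exact derivatives along the path. They give the jump densities of the left side of (5.2) and of $\mathfrak d$. The term $H(1-|z|^2)$ gives the jump density of $(2\langle\hat N,\mathbf c\rangle-|\mathbf c|^2)\mathbf H$. This proves (5.2).

### 5.3 Parallel coordinates

Put $\zeta_r=T_r\zeta$ and integrate (5.2) against $k_r(y,\cdot)$. Since $|D\zeta|\le C\mu$, freezing $J$ costs at most $Cr\omega_r(1+|V|^2)$, and $r\omega_r=o_r$. Thus, at every point and for every $V$, the right-hand density in (5.1) for $(u_r,\zeta_r)$ is at most
$$T_r\mathfrak m+o_r\,(1+|V|^2).$$
Also $\int T_r\mathfrak m\,dy\to\mathfrak m(S)$.

Solve for $U_r:M_r\to\mathbb R^n$, with mean zero, the Neumann problem
$$\Delta U_r=\mathbf b_r,\qquad\partial_\nu U_r=\varrho(x_r,Du_r)\,\zeta_r ,$$
where $\mathbf b_r$ is the compatible constant. The boundary data are bounded and converge a.e. to $N-\mathbf c$. Hence $\mathbf b_r\to0$ and $U_r$ is bounded in $H^1$. Reilly's formula, (5.1), and (3.2) applied to $|\nabla U_r|$ give
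$$\int_{M_r}|\nabla^2U_r|^2+|\mathbf c|^2\mathbf H(S)\le o(1)\Big(1+\int_{M_r}|\nabla^2U_r|^2\Big).$$

The measure $\mathbf H$ is nonnegative. It is not zero, since otherwise $N$ would be locally constant and $\deg Z=0$. Therefore $\mathbf c=0$, and a subsequence of $U_r$ converges to a map $U$ with
$$\nabla^2U=0,\qquad dU(\nu)=N\ \text{ a.e.}$$
All derivatives of $U$ are bounded, so $U$ is smooth up to the boundary.

The parallel map $dU$ is invertible. Otherwise $N\perp a$ a.e. for some unit vector $a$. By taking limits, every $\partial u(y)$ would contain a $p$ with $\mathsf N(x,p)\perp a$. Since $\langle\mathsf N,Z\rangle>0$, the map $Z$ would omit $a$, contrary to $\deg Z\ne0$.

So $\iota=\Gamma^{-1}U$ is an isometric immersion for some constant matrix $\Gamma$. In particular, $g$ is flat.

In these Euclidean coordinates, the boundary is locally the graph of a semiconvex function. Its Hessian is nonnegative a.e., because $A=P\ge0$, so the function is convex. Shortest paths in $M$ are therefore mapped to straight segments. Hence $\iota$ is an isometry onto a convex body. We identify $M$ with that body, so that $N=\Gamma\nu$ at regular points and $N_\pm=\Gamma\nu_\pm$ at edge points.

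### 5.4 The matrix $\Gamma$ is orthogonal

Put $\mathsf Q=\Gamma^*\Gamma-I$. Then $\mathsf Q(\nu,\nu)=0$ at regular points. From $dN=\Gamma A$, $dN\perp N$ and $P=A$, we get $A\mathsf Q\nu=0$ and $A\mathsf QA=0$ a.e. Hence $\langle\mathsf Q,A\rangle=0$ a.e.

At $\lambda$-almost every regular point, (F2) gives $\mathsf N_\nu\tau=\Gamma\tau$. So $\mathsf Q(\nu,\tau)=0$, and (S) gives $\mathsf Q(\tau,\tau)\le0$.

At $\lambda$-almost every edge point, (S) gives $\mathsf Q(\nu_-,\nu_+)\ge0$. If $\theta=\angle(\nu_-,\nu_+)$, the integral of $\mathsf Q(\tau,\tau)-\mathsf Q(\nu,\nu)$ over the normal arc is $-2\mathsf Q(\nu_-,\nu_+)/\sin\theta\le0$.

Now (2.1) with $W=(\mathsf Q\nu)^\top$ gives
$$\int(\mathsf Q(\tau,\tau)-\mathsf Q(\nu,\nu))\,d\kappa=0 .$$
So all these inequalities are equalities, and $\mathsf Q$ vanishes on $\operatorname{span}(\nu,\tau)$ for $\kappa$-almost every $(x,p)$.

Apply (2.1) once more, with $W=\langle x,\mathsf Q\nu\rangle(\mathsf Q\nu)^\top$, where $x$ is the position vector. By the identities just proved, every term containing curvature vanishes. What remains is $\int|\mathsf Q\nu|^2\,dA=0$. The normals of a convex body span $\mathbb R^n$, so $\mathsf Q=0$.

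Thus $U$ itself is an isometry onto a convex body, and $N=dU(\nu)$ is its Gauss map. This proves Theorem B, and with it Theorem A. ∎

## References

- [AA] G. Alberti, L. Ambrosio, *A geometrical approach to monotone functions in $\mathbb R^n$*, Math. Z. 230 (1999).
- [AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000, Chapter 3.
- [BBCH] C. Bär, S. Brendle, T.-K. A. Chow, B. Hanke, *Rigidity results for initial data sets satisfying the dominant energy condition*, J. Reine Angew. Math., doi:10.1515/crelle-2025-0080.
- [Bi] Y. Bi, *Dihedral rigidity for convex polytopes by smooth approximation*, arXiv:2608.06320.
- [Br] S. Brendle, *Scalar curvature rigidity of convex polytopes*, Invent. Math. 235 (2024).
- [BW] S. Brendle, Y. Wang, *On Gromov's rigidity theorem for polytopes with acute angles*, J. Reine Angew. Math. (2025).
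- [CW] X. Chai, G. Wang, *Scalar curvature comparison of rotationally symmetric sets*, arXiv:2304.13152.
- [HP] R. Harvey, J. Polking, *Removable singularities of solutions of linear partial differential equations*, Acta Math. 125 (1970).
- [JW] M. Jovanovic, J. Wang, *A scalar-mean curvature comparison theorem for manifolds with iterated conical singularities*, arXiv:2506.24059.
- [KM] A. Kolesnikov, E. Milman, *Poincaré and Brunn–Minkowski inequalities on the boundary of weighted Riemannian manifolds*, Amer. J. Math. 140 (2018).
- [KY1] D. Ko, X. Yao, *Scalar curvature comparison and rigidity of 3-dimensional weakly convex domains*, arXiv:2410.20548.
- [KY2] D. Ko, X. Yao, *Capillary minimal slicing and scalar curvature rigidity*, arXiv:2602.21071.
- [Lo] J. Lott, *Index theory for scalar curvature on manifolds with boundary*, arXiv:2009.07256.
- [WWXZ] G. Wang, J. Wang, Z. Xie, B. Zhu, *Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds*, arXiv:2609.15907.
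- [WWZ] J. Wang, Z. Wang, B. Zhu, *Scalar-mean rigidity theorem for compact manifolds with boundary*, arXiv:2409.14503.
- [WXY] J. Wang, Z. Xie, G. Yu, *On Gromov's dihedral extremality and rigidity conjectures*, arXiv:2112.01510.
- [Y] X. Yao, *A note on scalar curvature comparison rigidity for compact domains*, arXiv:2410.21238.
- [Z] T. Zamfirescu, *The curvature of most convex surfaces vanishes almost everywhere*, Math. Z. 174 (1980).
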